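\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\oF}{\overline{F}}
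\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Lower bounds for supersingular primes of Mumford's abelian fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen extended Elkies' theorem on supersingular primes to some abelian fourfolds of Mumford's type. We prove an unconditional quantitative version. It holds on every quaternionic Shimura curve, for every non-CM point with a real place or a suitable supersingular place of degree one. The number of supersingular primes of norm at most $X$ is at least $(\log X)^{2-\varepsilon}$ for all large $X$, unless it reaches $X^{1/2-\varepsilon}$, essentially the size predicted by Lang and Trotter, for arbitrarily large $X$. In either case it grows faster than every power of $\log\log X$. The proof combines Hilbert reciprocity on CM cycles with genus theory and the large sieve.
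\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Lang and Trotter \cite{LT} predict that a non-CM elliptic curve over $\bQ$ has on the order of $\sqrt X/\log X$ supersingular primes up to $X$. Elkies \cite{E87,E89} showed that there are infinitely many, also over any number field with a real embedding. His argument gives a lower bound of order $\log\log X$ under the generalized Riemann hypothesis (GRH) \cite{E91}. Fouvry and Murty \cite{FM} obtained slightly less than $\log\log\log X$ unconditionally.

Chen \cite{C25} proved infinitude for certain Kuga--Satake abelian varieties attached to a quaternion algebra $B$ over a totally real field $F$, and hence for some of Mumford's fourfolds \cite{Mu}. The Shimura curve there has genus $0$, and several class numbers are required to be $1$. The sequel \cite{C26} removes the genus hypothesis and the auxiliary class number hypotheses, and gives a lower bound of order $\log\log X$ under GRH. It still assumes that $F$ has narrow class number $1$, that $2$ is inert in $F$, that $B$ is split at all finite places, and that the point has a real embedding and satisfies a condition at $2$.

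\subsection{The main result}
Let $F$ be any totally real number field and $B$ any quaternion algebra over $F$ split at exactly one real place. Put $\bG=(B\otimes_F\bA_f)^\times/\bA_f^\times$, where $\bA_f$ is the ring of finite adeles of $F$. Let $\Sh=\varprojlim\Sh_U$ be the tower of Shimura curves over $F$, indexed by the compact open subgroups $U\subset\bG$.

Let $x\in\Sh(\oF)$ be a non-CM point, so that its stabilizer in $\bG$ is trivial. The elements of $\Gal(\oF/F)$ preserving the Hecke orbit $x\bG$ form the Galois group of a finite extension $K/F$. The formula $\sigma x=x\rho(\sigma)$ defines a continuous homomorphism $\rho:\Gal(\oF/K)\to\bG$. The field $K$ is contained in the residue field of $x$ at every level.

\begin{defn}
A place $w$ of $K$ above a place $v$ of $F$ is \emph{reflecting} if $K_w=F_v$ and one of the following holds:
\begin{enumerate}
\item $v$ is real;
\item $v$ lies above a prime $p$, $B_v$ is split, $x$ is supersingular at $w$, and the prime-to-$p$ part of $\rho$ is unramified at $w$ and sends Frobenius to an element of square $1$.
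\end{enumerate}
\end{defn}

Let $\pi_x(X)$ be the number of primes $\fp$ of $F$ with $N\fp\le X$ such that $x$ is supersingular at some prime of $K$ of residue degree one over $\fp$. Write $\log_j$ for the $j$-fold logarithm.

\begin{theorem}\label{thm:main}
Suppose that $x$ has a reflecting place. For every $\varepsilon>0$ there is $c>0$ such that, for every sufficiently large $X$, at least one of the following holds:
\begin{enumerate}
\item $\pi_x(X)\ge(\log X)^{2-\varepsilon}$;
\item $\pi_x(X')\ge X'^{\,1/2-\varepsilon}$ for some $X'$ with $\exp\bigl(c\log_2X/(\log_3X)^2\bigr)\le X'\le(\log X)^4$.
\end{enumerate}
\end{theorem}

Since $\pi_x$ is nondecreasing, this implies the following.

\begin{corollary}\label{cor:main}
Suppose that $x$ has a reflecting place. There is $c>0$ such that
\[\pi_x(X)\ge\exp\bigl(c\log_2X/(\log_3X)^2\bigr)\qquad\text{for all large }X.\]
For each $\varepsilon>0$, either $\pi_x(X)\ge(\log X)^{2-\varepsilon}$ for all large $X$, or $\pi_x(X)\ge X^{1/2-\varepsilon}$ for arbitrarily large $X$.
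\end{corollary}

In \S\ref{sec:examples} we translate this to abelian varieties. For Mumford's fourfolds it reads as follows.

\begin{theorem}\label{thm:Mumford}
Let $A$ be a non-CM abelian fourfold in one of Mumford's families, attached to $(F,B)$ and defined over a number field $K'$. Assume that
\begin{enumerate}
\item $K'$ has a real embedding, or
\item $A$ has good supersingular reduction at a prime of $K'$ with completion $\bQ_p$, where $p>3$ is unramified in $F$ and $B$ is split above $p$.
\end{enumerate}
Then the bounds of Theorem \ref{thm:main} and Corollary \ref{cor:main} hold for the number of primes of $F$ of norm at most $X$ lying below a prime of $K'F$ at which $A$ has good supersingular reduction.
\end{theorem}

\begin{rem}
The non-CM points treated in \cite{C25,C26} have real places, so Theorem \ref{thm:main} applies to all of them. In fact it applies whenever $\pi_x$ is unbounded (Remark \ref{rem:necessary}).

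Two natural statements remain unproved. We do not obtain the Lang--Trotter order of magnitude, or even a fixed power of $\log X$, for all large $X$. We also prove nothing for points without a reflecting place, such as Elkies' example over $\bQ(i)$ in \cite{E87}.
\end{rem}

\subsection{Related works and heuristics}
Infinitude was proved for points on various curves of genus $0$ in \cite{Sa,J,BG,LMPT,N}. Some totally imaginary cases appear in \cite[p.~566]{E87}, \cite{J} and \cite{N}. When $x$ has a reflecting place, the Lang--Trotter model suggests that a prime $\fp$ should be counted by $\pi_x$ with probability about $N\fp^{-1/2}$. Thus the exponent $1/2$ in Theorem \ref{thm:main} is the expected one.

We borrow several ideas. Applying reciprocity to CM cycles is due to Elkies. The use of a function with divisor in the Hecke orbit of $x$ comes from \cite{C26}, where it is credited to Lam. The description of real points goes back to Shimura \cite{Sh}, and is combined with Hecke equidistribution in \cite{LMPT,C25}. Nguyen \cite{N} computes a dyadic symbol from the locally rational CM points alone. The rank two lattice in \S\ref{sec:finite} is the analogue of the one behind the upper bound $O(X^{3/4})$ of \cite{Ka,E91}. We use the large sieve as Linnik \cite{Li} did for the least quadratic non-residue.

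\subsection{The strategy of the proof}
We fix a function $g$ on the Shimura curve and an element $d\in F^\times$, and apply Hilbert reciprocity to $(d,g(Z))$ for many CM cycles $Z$. If the symbol at the reflecting place is $-1$, then it is also $-1$ at another prime, which apart from finitely many exceptions is supersingular. There are about $Y$ such cycles of discriminant at most $Y$, and the resulting primes have norm at most $\exp(Y^{1/2+\varepsilon})$.

The difficulty is that one prime may serve many cycles. We show that $\fp$ serves a proportion of at most about $N\fp^{-1/2}$ of them, so that only small primes are a danger. These are removed by genus theory. Each new prime in the discriminant of $Z$ makes $g(Z)$ a norm from one more quadratic field, and so removes about half of the remaining primes. A set of $N$ primes can therefore be removed with about $\log N$ auxiliary primes, whereas Elkies' argument imposes $N$ splitting conditions.

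\subsection{Organization of the paper}
The local geometry of Shimura curves is collected in \S2. The cycles and the function $g$ are constructed in \S3. We study the symbols at varying primes in \S4, and the symbol at the reflecting place in \S5. The count is completed in \S6, and \S7 treats abelian varieties.

\subsection{Notation and conventions}
Put $n=[F:\bQ]$. For each place $\ell$ of $F$ we fix an embedding $\oF\to\oF_\ell$ and write $(\,,\,)_\ell$ for the Hilbert symbol. When a place of $K$ is under discussion, the embedding is chosen to induce it. A superscript $v$ on an adelic object omits the component at $v$; for real $v$ it has no effect on finite adeles. Reduced norms of elements given modulo scalars are taken modulo squares. Implied constants may depend on $x$, on the data fixed in \S3, and on $\varepsilon$.

\section{Preliminaries}

\subsection{The Shimura curves}
We refer to \cite[\S3.1]{YZZ}. Let $v$ be a real place, or a finite place at which $B$ is split. Let $B(v)$ be the quaternion algebra over $F$ that agrees with $B$ at the finite places other than $v$ and is ramified at the real places other than $v$. It is split at $v$ if $v$ is real, and ramified at $v$ otherwise. Let $k_v$ be $\bC$ in the first case and the unramified quadratic extension of $F_v$ in the second. Put $G(v)=B(v)^\times/F^\times$, and let $G(v)^+$ consist of the elements whose reduced norm is a norm from $k_v$.

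At a real place $v$ the complex points of $\Sh$ are $G(v)\backslash\cH^\pm\times\bG$. The reciprocity law for geometric components shows that if $y\in\Sh(\oF)$ and $\sigma y=yh$ with $h\in\bG$, then
\begin{equation}\label{eq:components}
\sigma(\sqrt c)/\sqrt c=\prod_{\ell\text{ finite}}(c,\nrd h_\ell)_\ell\qquad(c\in F^\times).
\end{equation}
A CM point $y$ has stabilizer $T(F)$, where $T$ is the torus $L^\times/F^\times$ of a CM extension $L/F$ and $T(\bA_f)$ is embedded in $\bG$. Shimura's reciprocity law says that the Artin symbol of a finite idele $t$ of $L$ sends $y$ to $yt^{\pm1}$. The sign will not matter.

\subsection{Integral model}\label{sec:model}
Let $v$ be finite, with $B_v$ split and residue field of order $q$. Let $U_v$ be hyperspecial, that is, the stabilizer of a vertex of the Bruhat--Tits tree, and put $\Sh^v=\Sh/U_v$. We use the following results of Carayol \cite{Ca} and Gross \cite{Gr}; see also \cite[\S5]{Z} and \cite[\S8.2]{YZZ}. For $F=\bQ$ they are classical.

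\begin{enumerate}
\item[(I1)] The curves $\Sh_{U_vU^v}$ have smooth models over $\cO_{F_v}$, with an action of $\bG^v$. For small $U^v$ the transition maps are \'etale away from the cusps. A point over a finite extension of $\breve F_v$ that does not specialize to a cusp carries a divisible $\cO_{F_v}$-module of dimension $1$ and height $2$. The fibre of $\Sh\to\Sh^v$ is the set of bases of its Tate module up to scalars. The point is \emph{supersingular} if the module is connected. This property is invariant under $\bG$, and holds for a CM point if $v$ does not split in its CM field.
\item[(I2)] The stabilizer in $\bG^v$ of a supersingular point of the special fibre of $\Sh^v$ is $G(v)^+$, for a suitable identification of $B$ and $B(v)$ over $\bA_f^v$. Its formal neighbourhood is the Lubin--Tate deformation space, with the natural action of $G(v)^+$.
\item[(I3)] Each subfield $k\simeq k_v$ of $B(v)_v$ determines a canonical lifting $P_k$ over $\breve F_v$. A unit $\gamma$ of the maximal order $\cO_{B(v)_v}$ satisfies $P_k\gamma=P_{\gamma^{-1}k\gamma}$, and
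\begin{equation}\label{eq:Gross}
P_k\gamma\equiv P_k\bmod v^j\iff\gamma\in\cO_k+v^{j-1}\cO_{B(v)_v}.
\end{equation}
If $k=L_v$ for a subfield $L\subset B(v)$, then $P_k$ is a CM point with field $L$, and $L_v^\times/F_v^\times$ embeds in $U_v$.
\end{enumerate}

For finite $v$, a \emph{leaf} is the set of points of $\Sh^v(k_v)$ with a given supersingular reduction. It consists exactly of the $P_k$. Indeed, the CM points among the $P_k$ are dense in them and are defined over $k_v$ by reciprocity. By \eqref{eq:Gross}, the compact set of all $P_k$ has $q^{2(j-1)}$ classes modulo $v^j$, as many as the leaf has.

For real $v$, put $\Sh^v=\Sh$ and call a path component of $\Sh(\bC)$ a leaf. It is a copy of $\cH$ with stabilizer $G(v)^+$. Its points $P_k$ are again indexed by the subfields $k\simeq k_v$ of $B(v)_v$.

In both cases we write $P_u$ for $P_{F_v(u)}$, and $\sigma_v$ for a Frobenius element or for complex conjugation.

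\begin{lemma}\label{lem:Frob}
Let $\cD$ be a leaf. Let $P\in\Sh^v(\oF)$ lie on $\cD$ or, if $v$ is finite, have the same reduction as $\cD$. Suppose that $\sigma_vP=P\varphi$ with $\varphi\in\bG^v$. Then $\varphi\in G(v)\smallsetminus G(v)^+$. A point $P_k\in\cD$ satisfies $\sigma_vP_k=P_k\varphi$ if and only if $\varphi$ anticommutes with the trace zero elements of $k$.
\end{lemma}
\begin{proof}
The leaves $\cD$ and $\sigma_v\cD=\cD\varphi$ have the same stabilizer, so $\varphi$ normalizes $G(v)^+$. Commutators in $G(v)^+$ have canonical lifts to $B(v)^\times$, and these generate the $F$-algebra $B(v)$. Hence conjugation by $\varphi$ preserves $B(v)$, and $\varphi\in G(v)$ by the Skolem--Noether theorem.

Take $c\in F^\times$ with $F_v(\sqrt c)=k_v$, positive at the real places other than $v$. By \eqref{eq:components} and Hilbert reciprocity, $(c,\nrd\varphi)_v=-1$. Thus $\varphi\notin G(v)^+$.

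The map $P'\mapsto(\sigma_vP')\varphi^{-1}$ is a continuous self-map of $\cD$. Comparing stabilizers shows that it sends a CM point $P_k$ to $P_{\varphi k\varphi^{-1}}$. By density it does so for all $k$. Finally, $\varphi$ lies in no $k$, so it normalizes $k$ exactly when it induces the nontrivial automorphism of $k$.
\end{proof}

\begin{lemma}\label{lem:level}
Let $w\mid v\mid p$ satisfy $K_w=F_v$. Suppose that $B_v$ is split, that $x$ is supersingular at $w$, and that the prime-to-$p$ part of $\rho$ is unramified at $w$. Then the image of $\rho_v$ lies in a hyperspecial subgroup $U_v$, and the image of $x$ in $\Sh^v$ is unramified at $w$. If $p>3$ is unramified in $F$, then $w$ is reflecting.
\end{lemma}
\begin{proof}
Let $I$ be the inertia group. Apply \eqref{eq:components} with an element $c$ that generates $k_v$ and is a square at the other places above $p$. It shows that the reduced norms of $\rho_v(I)$ have even valuation. So the compact group $\rho_v(I)$ fixes a vertex; let $U_v$ be its stabilizer.

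The group $\rho^v(I)$ fixes the reduction of $x$ in $\Sh^v$, so it lies in $G(v)$. It is trivial away from $p$, and hence trivial. Thus $x$ gives a formal module of height $2$ over the integers of $\breve F_v$. Its nonzero $v$-torsion points are the roots of an Eisenstein polynomial, so $I$ is transitive on the neighbours of our vertex. The vertex is therefore the only point of the tree fixed by $I$. The compact image of $\rho_v$ fixes some point, and so lies in $U_v$.

By Lemma \ref{lem:Frob}, $\rho^v(\sigma_v)$ is represented by some $\varphi\in B(v)^\times$ whose norm has odd valuation at $v$. It has finite order in $G(v)$, since $B(v)$ is definite and $\rho$ has compact image. For odd $p$, the root of unity $-\varphi/\bar\varphi$ is congruent to $1$ in the ramified extension $F_v(\varphi)$, so its order is a power of $p$. If $p>3$ is unramified in $F$, this forces $\bar\varphi=-\varphi$.
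\end{proof}

\begin{rem}\label{rem:necessary}
At a fixed small level, $x$ is integral and unramified at almost all places. By (I1), the prime-to-$p$ part of $\rho$ is then unramified at almost all $w$. So all but finitely many of the places counted by $\pi_x$ are reflecting.
\end{rem}

\section{CM points}

In this section we construct the cycles $Z_\Lambda$ and the function $g$. We fix a reflecting place $w\mid v$, and we take it to be real if $K$ has a real place.

\subsection{Auxiliary data}
Choose $U=\prod U_\ell$ containing the image of $\rho$, with $U_v$ hyperspecial if $v$ is finite. From now on $\Sh_U$ includes its cusps, if it has any. By Lemmas \ref{lem:Frob} and \ref{lem:level}, $x$ lies on a leaf $\cD$, and $\varphi=\rho^v(\sigma_v)$ is an involution in $G(v)\cap U^v$. Represent it by an element of $B(v)$, and put
\[a=\varphi^2\in F^\times,\qquad E=F[\varphi],\qquad W=\{u\in B(v):u\varphi=-\varphi u\}.\]
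Then $W$ is free of rank one over $E$. The algebra $E$ is a field, except possibly when $B=M_2(\bQ)$ and $v$ is real. We call $E\simeq\bQ\times\bQ$ the \emph{split case}.

Let $\tau=v$ if $v$ is real, and let $\tau$ be any real place otherwise. Let $S$ be a finite set of places containing $v$, the real and dyadic places, and the places where $U_\ell$ is not hyperspecial. Enlarge $S$ so that $\cO_{F,S}$ is a principal ideal domain and the models of \S\ref{sec:model} give a smooth projective model $\cS$ of $\Sh_U$ over $\cO_{F,S}$. Note that $E$ is unramified outside $S$.

\begin{lemma}
There is $d\in F^\times$ with $F_v(\sqrt d)=k_v$ that is negative at $\tau$, is a square at the places of $S\smallsetminus\{v,\tau\}$, and has odd valuation outside $S$ only at primes split in $E$.
\end{lemma}
\begin{proof}
Let $d_\ell$, for $\ell\in S$, be the prescribed square classes. If $v$ is real, then $a>0$ at $v$ and every $(a,d_\ell)_\ell$ is $1$. If $v$ is finite, then $a$ is totally negative with odd valuation at $v$, and the symbol is $-1$ exactly at $v$ and $\tau$. There is thus a quaternion algebra with these invariants that is split outside $S$. It is split by $E$, so it has the form $(a,d)$. By weak approximation, we may multiply $d$ by a norm from $E$ to put it in the classes $d_\ell$. The last assertion follows from $(a,d)_\ell=1$ for $\ell\notin S$.
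\end{proof}

Choose a nonempty finite set $Q$ of primes outside $S$, all split in $E$, containing those where $d$ has odd valuation. By Chebotarev's theorem we may arrange that an $S$-unit which is a square at every prime of $Q$ lies in $\{1,a\}F^{\times2}$. Put $S_0=S\cup Q$.

\subsection{CM cycles}
Call $u\in W$ \emph{admissible} if $F_v(u)\simeq k_v$ and if, for each $\ell\in Q$, we have $u\notin U_\ell$ and $u^2\in F_\ell^{\times2}$. If $B(v)=M_2(\bQ)$ and $a$ is not a square, we also require $u^2\in\bQ_{\ell_0}^{\times2}$ at one fixed prime $\ell_0\in S$ where $a$ has odd valuation. These conditions are open and locally solvable. For instance, at $\ell\in Q$ we may diagonalize $\varphi$ and take $u$ antidiagonal, with entries $1$ and the square of a uniformizer.

For admissible $u$, let $T_u$ be the torus of the CM field $L=F(u)$, and put $U_{u,\ell}=T_u(F_\ell)\cap U_\ell$. Let $\cT_\ell(u)$ be the $2$-torsion subgroup of $T_u(F_\ell)/U_{u,\ell}$, viewed as a set of cosets of $U_\ell$. For $\ell\notin S$, scale $u$ to be primitive in $M_2(\cO_{F_\ell})$. The order cut out in $L_\ell$ is then $\cO_{F_\ell}[u]$, which gives the following.
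\begin{enumerate}
\item[(T1)] If $u\in U_\ell$, then $L_\ell$ is unramified, $U_{u,\ell}$ is the maximal compact subgroup, and $\cT_\ell(u)$ is trivial.
\item[(T2)] If $u\notin U_\ell$, then $U_{u,\ell}$ is a pro-$p$ group with $p$ odd. Its elements are squares, and $\cT_\ell(u)=\{U_\ell,uU_\ell\}$.
\end{enumerate}
Let $\cT(u)$ be the finite group $\prod\cT_\ell(u)$, the product being over the finite places $\ell\ne v$.

Let $y_u\in\Sh_U$ be the image of $P_u\in\cD$, and let $Z_u$ be its Galois orbit over $F$. By Lemma \ref{lem:Frob} we have $F(y_u)\subset F_v$, while $L\not\subset F_v$. So $Z_u$ is also the orbit over $L$, which is the image of $P_uT_u(\bA_f^v)$. All of its points are defined over $k_v$.

\begin{lemma}\label{lem:genus}
The field $F(y_u)$ contains $\sqrt{du^2}$. It also contains $\sqrt\nu$ if $\nu\in F^\times$ is a square at every place of $S_0$ and has odd valuation only at primes where $u\notin U_\ell$.
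\end{lemma}
\begin{proof}
Let $c$ be $d$ or $\nu$. We claim that $(c,\nrd t)_\ell=1$ for all finite $\ell$ and all $t\in U_{u,\ell}$. For $\ell\in S$, either $c$ is a square or $F_\ell(\sqrt c)=L_\ell$. For $\ell\notin S$, either both entries have even valuation or (T2) applies. By reciprocity, $\sqrt c\in L(y_u)$. Now $L(y_u)\cap F_v=F(y_u)$, and both $du^2$ and $\nu$ are squares in $F_v$.
\end{proof}

\begin{lemma}\label{lem:rational}
The map $t\mapsto P_ut$ is a bijection from $\cT(u)/\{1,u\}$ to $Z_u(F_v)$.
\end{lemma}
\begin{proof}
For $t\in T_u(\bA_f^v)$ we have $\sigma_v(P_ut)=P_u\varphi t=P_ut^{-1}\varphi$. So the image of $P_ut$ is rational if and only if $t^2\in\gamma U^v$ for some $\gamma\in T_u(F)$.

For such $\gamma$, the class $\nrd\gamma$ is that of an $S$-unit, and it is a square at $Q$ by (T2). Hence it is $1$ or $a$. Suppose it is a nonsquare $a$. Then $B(v)=(a,u^2)$ is split, so it is $M_2(\bQ)$. But $L$ splits at $\ell_0$, so norms from $U_{u,\ell_0}$ have even valuation, a contradiction. Thus $\nrd\gamma=1$, and $\gamma$ is a square in $T_u(F)$ by Hilbert's Theorem 90. After changing $t$ by an element of $T_u(F)$, we have $t\in\cT(u)$.

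Two elements of $\cT(u)$ give the same point exactly when they differ by some $\gamma\in T_u(F)$ with $\gamma^2\in U^v$. The group $T_u(F)\cap U^v$ is finite, and has odd order by (T2). So modulo this group $\gamma$ is $1$ or $u$.
\end{proof}

\subsection{The function $g$}
Let $\mathcal V$ be the $\bZ/2$-vector space with basis the closed points of $\Sh_U$ in the image of $x\bG$. For $D\in\mathcal V$, let $\overline D$ be its closure in $\cS$.

\begin{proposition}\label{prop:g}
There are $D\in\mathcal V$, a function $g\in F(\Sh_U)^\times$ and an admissible $u_0$ such that:
\begin{enumerate}
\item $\dv g\equiv\overline D\pmod 2$ on $\cS$;
\item if $v$ is finite, then $g\ge0$ on $\Sh_U(F_\tau)$ away from its poles;
\item $\sum_{t\in\cT(u_0)}\ord_{xt}g$ is odd.
\end{enumerate}
\end{proposition}
\begin{proof}
The group $\Pic(\cS)/2$ is finite, by the Mordell--Weil theorem and the finiteness of class numbers. So the $D$ admitting a function as in (1) form a subspace of finite codimension. If $v$ is finite, then $K$ is totally imaginary and $D$ has no real points. Hence $g$ has constant sign on each of the finitely many components of $\Sh_U(F_\tau)$. Therefore the $D$ admitting a function as in (1) and (2) form a subspace $\mathcal V_0$ of finite codimension.

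For admissible $u$, let $\mu_u(D)$ be the sum of the multiplicities in $D$ of the points $xt$, for $t\in\cT(u)$. Only finitely many linear forms vanish on $\mathcal V_0$, so it suffices to find infinitely many different $\mu_u$.

Let $\ell\notin S_0$ split in $E$. By weak approximation there is an admissible $u$ with $u\notin U_\ell$. Let $u_\ell\in\cT(u)$ be the element equal to $u$ at $\ell$ and to $1$ elsewhere. If $xt$ and $xu_\ell$ are Galois conjugate in $\Sh_U$, then $t\in\rho(\sigma)u_\ell U\subset Uu_\ell U$ for some $\sigma$. This forces $t=u_\ell$ in $\cT(u)$. So $\mu_u$ is $1$ on the closed point of $xu_\ell$. For the same reason these closed points are distinct for distinct $\ell$. Each $\mu_u$ has finite support, so infinitely many of them are different.
\end{proof}

Fix $D$, $g$ and $u_0$. Let $S_1$ be the finite set of primes outside $S_0$ at which $u_0\notin U_\ell$, or which ramify in the CM field of a CM point of $\dv g$. Choose representatives $t_i$ of $\cT(u_0)$, with component $1$ wherever the coset is trivial and otherwise, outside $S_0$, with component $u_0$. Put
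\[U'=\bigcap_i t_iUt_i^{-1},\qquad g^*(P)=\prod_i g(Pt_i).\]
Then $\varphi\in U'$, and $g^*$ is a rational function on $\Sh_{U'}$ over $F$. It has odd order at $x$, because the maps in the tower are unramified at non-CM points.

\subsection{A family of cycles}
Let $T_E$ be the torus $E^\times/F^\times$, and let $\Theta$ be the group of squares in $T_E(F_v)$. For finite $\ell\in S_0\smallsetminus\{v\}$, let $V_\ell$ be the group of squares of elements of $T_E(F_\ell)\cap U'_\ell$. For $\ell\notin S_0$, let $V_\ell=T_E(F_\ell)\cap U_\ell$, which is the maximal compact subgroup. In all cases $V_\ell\subset U'_\ell$, since conjugation by $u_0$ inverts $T_E$.

Let $\lambda\notin S_0\cup S_1$ be a prime split in $E$. A \emph{prime element} at $\lambda$ is an element $\varpi\in T_E(F)\cap\Theta$ that generates $T_E(F_\lambda)/V_\lambda\simeq\bZ$ and lies in $V_\ell$ for all finite $\ell\ne v,\lambda$. Its norm $\nu(\varpi)=\nrd\varpi$ is a square at every place of $S_0$, and has odd valuation only at $\lambda$. Since $\cO_{F,S}$ has class number $1$,\begin{equation}\label{eq:nu}
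\text{the square class of }\nu(\varpi)\text{ depends only on }\lambda.
\end{equation}

The letters $\Lambda$ and $M$ will denote finite sets of prime elements at distinct primes. Let $\fn(\Lambda)$ be the product of these primes. For nonempty $\Lambda$, put
\[u_\Lambda=\Bigl(\prod_{\varpi\in\Lambda}\varpi\Bigr)u_0,\qquad Z_\Lambda=Z_{u_\Lambda}.\]
At a finite $\ell\in S_0\smallsetminus\{v\}$ we have, up to scalars, $u_\Lambda=\kappa^2u_0=\kappa u_0\kappa^{-1}$ with $\kappa\in U'_\ell$. At a prime $\ell\notin S_0$ not dividing $\fn(\Lambda)$ we have $u_\Lambda U_\ell=u_0U_\ell$. It follows that $u_\Lambda$ is admissible and that
\begin{equation}\label{eq:same}
\cT_\ell(u_\Lambda)=\cT_\ell(u_0)\qquad\text{for finite }\ell\ne v,\ \ell\nmid\fn(\Lambda).
\end{equation}
At a prime dividing $\fn(\Lambda)$, a primitive multiple of $u_\Lambda$ has norm of valuation $1$. In particular $Z_\Lambda$ avoids $\dv g$, and we may define
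\[g(Z_\Lambda)=\prod_{y\in Z_\Lambda(\oF)}g(y)\in F^\times,\qquad e(\Lambda)=(d,g(Z_\Lambda))_v.\]

\begin{lemma}\label{lem:height}
If $\ord_\fp g(Z_\Lambda)\ne0$, then $\log N\fp\ll(N\fn(\Lambda))^{1/2+\varepsilon}$.
\end{lemma}
\begin{proof}
Put $\Delta=N\fn(\Lambda)$ and $L=F(u_\Lambda)$. At $S_0\cup S_1$ the local data stay in fixed compact sets, and elsewhere the order cut out in $L$ is maximal. Thus $|\disc L|\asymp\Delta$, the conductor is bounded, and $\deg Z_\Lambda\ll h(L)\ll\Delta^{1/2+\varepsilon}$. It remains to show that the points of $Z_\Lambda$ have Weil height $O(\Delta^\varepsilon)$.

Uniformize the components of $\Sh_U$ at the split real place of $B$, and fix a maximal order $\cO_B$. As in \cite[\S2]{Ca}, a point $z\in\cH$ defines a polarized abelian variety $A_z$ with lattice $\cO_B\otimes\bZ[i]$. Its complex structure is left multiplication by a square root of $-1$ fixing $z$ at the split place, and multiplication by $i$ at the other real places. This gives a nonconstant map from a finite cover of each component to a moduli space of abelian varieties. By \cite{Fa}, the height of the point $z$ is $O(1+|h_{\mathrm{Fal}}(A_z)|)$.

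If $z$ represents a point of $Z_\Lambda$, an order of bounded index in $\cO_{L(i)}$ acts on $A_z$, and the complex structure lies in $L(i)\otimes\bR$. So $A_z$ admits an isogeny of bounded degree to a product of two abelian varieties with CM by $\cO_{L(i)}$. These have Faltings height $O(|\disc L(i)|^\varepsilon)$, by Tsimerman's consequence \cite[\S3]{Ts} of the averaged Colmez formula.
\end{proof}

\section{Non-Archimedean places}\label{sec:finite}

We show that $e(\Lambda)=-1$ produces a supersingular prime, and we bound how often a given prime is produced. Let $\cP$ be the set of primes $\fp\notin S_0$ such that $\overline D$ has a supersingular point with values in $\cO_F/\fp$. The scheme $\overline D$ is \'etale over almost all $\fp$, and the residue fields of $D$ contain $K$. Hence
\begin{equation}\label{eq:P}
\#\{\fp\in\cP:N\fp\le X\}\le\pi_x(X)+O(1).
\end{equation}

We say that $\fp$ \emph{survives} $\Lambda$ if it is not inert in $F(\sqrt{\nu(\varpi)})$ for any $\varpi\in\Lambda$. We say that $\fp\notin S_0\cup S_1$ is \emph{attached} to $\Lambda$ if it is inert in $F(u_\Lambda)$ and some point of $Z_\Lambda(F_\fp)$ reduces to a point of $\overline D$. An attached prime lies in $\cP$ by (I1).

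\begin{proposition}\label{prop:reciprocity}
If $e(\Lambda)=-1$, then there is a prime $\fp\notin S_0$ with $\ord_\fp g(Z_\Lambda)$ odd that survives $\Lambda$ and either lies in $S_1$ or is attached to $\Lambda$.
\end{proposition}
\begin{proof}
Put $r=g(Z_\Lambda)$ and $\delta=u_\Lambda^2$. By Lemma \ref{lem:genus}, $r$ is a norm from $F(\sqrt{d\delta})$ and from each $F(\sqrt{\nu(\varpi)})$. In particular $(d,r)_\ell=(\delta,r)_\ell$ for all $\ell$.

This symbol is $1$ on $S\smallsetminus\{v,\tau\}$, where $d$ is a square, and on $Q$, where $\delta$ is a square. If $\tau\ne v$, it is $1$ at $\tau$ by Proposition \ref{prop:g}(2). By Hilbert reciprocity it is $-1$ at some $\fp\notin S_0$. Then $\ord_\fp r$ is odd, and neither $d$ nor $\delta$ is a square in $F_\fp$. A norm has even valuation at inert primes, so $\fp$ survives $\Lambda$.

Hilbert reciprocity for $(d,\nu(\varpi))$ shows that $d$ is a square at every prime dividing $\fn(\Lambda)$. So $\fp\nmid\fn(\Lambda)$. Suppose that $\fp\notin S_1$. By (T1), $\fp$ is inert in $F(u_\Lambda)$ and all points of $Z_\Lambda$ are defined over $k_\fp$. Conjugate pairs contribute an even amount to $\ord_\fp r$. Hence $\ord_\fp g(y)$ is odd for some $y\in Z_\Lambda(F_\fp)$, and this $y$ meets $\overline D$ by Proposition \ref{prop:g}(1).
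\end{proof}

\begin{lemma}\label{lem:class}
Let $E'/F$ be a CM extension and let $Y\ge1$. An ideal class of $E'$ contains $O_F(1+Y|\disc E'|^{-1/2})$ integral ideals of norm at most $Y$ that are divisible by no prime of $F$.
\end{lemma}
\begin{proof}
Write the ideals as $\alpha\mathfrak b^{-1}$, with $\alpha$ in a fixed ideal $\mathfrak b$. After multiplication by a unit of $F$, each $\alpha$ lies in a ball in $E'\otimes\bR$ of volume $O(Y\,N\mathfrak b)$. If all the $\alpha$ lie on one $F$-line, there is at most one ideal. Otherwise a bounded dilate of the ball contains $2n$ independent vectors of $\mathfrak b$. The number of lattice points in it is then at most a constant times its volume divided by the covolume, and the covolume is $\asymp N\mathfrak b\,|\disc E'|^{1/2}$.
\end{proof}

\begin{proposition}\label{prop:sparse}
Fix $M$ and $\fp$. Let $\Lambda$ range over the sets with $\fn(\Lambda)$ prime to $\fn(M)$ and of norm at most $Y$, such that $\fp$ is attached to $\Lambda\cup M$. The number of ideals $\fn(\Lambda)$ that occur is
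\[O\bigl(2^{\#M}(1+Y\,N\fp^{-1/2})\bigr),\]
uniformly in $M$ and $\fp$.
\end{proposition}
\begin{proof}
There are at most $\deg D$ points of $\overline D$ modulo $\fp$, so we may fix the one that is met. Fix also a leaf in $\Sh^\fp$ above it. For each $\Lambda$, lift the given point of $Z_{\Lambda\cup M}(F_\fp)$ to a point $P$ of this leaf.

The stabilizer of $P$ contains an involution $u'\in G(\fp)^+$ that is conjugate under $U^\fp$ to $u_{\Lambda\cup M}$. Since $P$ is rational on $\Sh_U$, we have $\sigma_\fp P=P\varphi'$ with $\varphi'\in U^\fp$. By Lemma \ref{lem:Frob}, $\varphi'$ lies in $G(\fp)\smallsetminus G(\fp)^+$ and anticommutes with $u'$. The group $G(\fp)\cap U^\fp$ is finite, of order bounded in terms of $F$. So we may fix $\varphi'$ as well. Then $E'=F(\varphi')$ is a CM field ramified at $\fp$, and all the $u'$ lie on one $E'$-line $W'$. Let $u'_1$ be one of them.

For $\ell\notin S_0\cup S_1\cup\{\fp\}$ we have $\varphi'\in U_\ell$, so $W'_\ell\cap M_2(\cO_{F_\ell})$ is generated over $\cO_{E'_\ell}$ by a matrix $b_\ell$ with unit determinant. At the other finite places put $b_\ell=u'_1$. The ideal $\mathfrak a$ of the idele $(u'b_\ell^{-1})_\ell$ lies in a class of $E'$ that is independent of $\Lambda$.

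We now read off $\mathfrak a$ modulo ideals of $F$.
\begin{itemize}
\item At $\fp$ there are two possibilities.
\item At $\ell\in S_0\cup S_1$ there are $O(1)$ possibilities, because $u'u_1'^{-1}$ lies in a fixed compact subset of $B_\ell^\times/F_\ell^\times$.
\item At $\ell\mid\fn(\Lambda\cup M)$, a primitive multiple of $u'$ has norm of valuation $1$. So $\ell$ splits in $E'$, and we get one of its two prime factors.
\item At all other places $\mathfrak a$ is trivial.
\end{itemize}
Thus $\fn(\Lambda)$ is the relative norm of an ideal as in Lemma \ref{lem:class}, lying in one of $O(2^{\#M})$ classes. Since $|\disc E'|\ge N\fp$, the result follows.
\end{proof}

\section{The reflecting place}

In this section we compute $e(\Lambda)$. We then construct a set $M$ that removes the small primes, and many $\Lambda$ with $e(\Lambda\cup M)=-1$.

\subsection{CM points on the fixed locus}
Let $\eta=(d,\,\cdot\,)_v$, which is the sign or $(-1)^{\ord_v}$. By Lemma \ref{lem:Frob} and Hilbert's Theorem 90, the points of $\cD$ with $\sigma_vP=P\varphi$ are the $P_{\theta u_0}$ with $\theta\in\Theta$. They are $F_v$-rational on $\Sh_{U'}$, and $x=P_{\theta_xu_0}$ for some $\theta_x\in\Theta$. Away from the zeros and poles of $g^*$, put
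\[f(\theta)=\eta\bigl(g^*(P_{\theta u_0})\bigr).\]

\begin{lemma}\label{lem:formula}
If $\Lambda=\{\varpi_0,\dots,\varpi_m\}$, then $e(\Lambda)=\prod f(\varpi_0\varpi_1^{\pm1}\cdots\varpi_m^{\pm1})$, the product being over the $2^m$ choices of signs.
\end{lemma}
\begin{proof}
Put $u=u_\Lambda$, and let $\lambda_j$ be the prime of $\varpi_j$. Conjugate pairs of points of $Z_\Lambda$ contribute norms from $k_v$, so only $Z_\Lambda(F_v)$ matters. By Lemma \ref{lem:rational}, (T2) and \eqref{eq:same},
\[e(\Lambda)=\prod_{I\subset\{1,\dots,m\}}\eta\Bigl(g^*\Bigl(P_u\prod_{j\in I}u_{\lambda_j}\Bigr)\Bigr).\]
The element $\gamma=\prod_{j\in I}\varpi_j$ of $G(v)^+$ defines the same coset of $U'^v$ as $\prod_{j\in I}u_{\lambda_j}$. Finally, $P_u\gamma=P_{\gamma^{-1}u\gamma}=P_{\gamma^{-2}u}$.
\end{proof}

For small $s\in F_v$, let $[s]\in\Theta$ be the class of $\exp(s\varphi)$. We normalize the absolute value of $F_v$ to extend the usual one on $\bR$ or $\bQ_p$.

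\begin{lemma}\label{lem:jump}
The quotient $f(\theta_x[s])/\eta(s)$ is constant for small $s\ne0$.
\end{lemma}
\begin{proof}
The map from the leaf to $\Sh_{U'}$ is \'etale at $x$, and $g^*$ has odd order there. For real $v$ this proves the lemma.

For finite $v$, write $x=P_k$, and let $\varphi_0\in F_v\varphi$ be a uniformizer of $B(v)_v$. The maximal order is $\cO_k\oplus\cO_k\varphi_0$, and $P_{\theta_x[s]u_0}=x[-s/2]$. By \eqref{eq:Gross}, a local parameter at $x$ has valuation $\ord_vs+\text{const}$ at this point.
\end{proof}

\subsection{Equidistribution}
Let $H$ be a large parameter. A \emph{window} is a set $\{\theta[s]:|s|<H^{-7}\}$ with $\theta\in\Theta$. In the split case, the only window is by definition $\Theta$ itself. We write $(\nu/\fp)$ for the quadratic character of $F(\sqrt\nu)/F$ at $\fp$.

We use the prime number theorem for Hecke characters with the classical error term \cite[Theorems 5.13 and 5.35]{IK}. Let $\psi$ be a unitary Hecke character of a fixed number field, trivial on the diagonal $\bR_{>0}$, of analytic conductor at most $q$. Then
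\begin{equation}\label{eq:PNT}
\sum_{N\mathfrak l\le y}\psi(\mathfrak l)\log N\mathfrak l=\delta_{\psi=1}\,y-\frac{y^\beta}{\beta}+O\Bigl(y(\log qy)^4\exp\Bigl(\frac{-c_0\log y}{\sqrt{\log y}+\log q}\Bigr)\Bigr).
\end{equation}
The term $y^\beta/\beta$ comes from an exceptional zero, and can occur only if $\psi^2=1$.

\begin{lemma}\label{lem:equi}
There is a constant $C$ such that the following hold for all large $H$ and all windows $J$.
\begin{enumerate}
\item If $C(\log H)^2\le\log y\le H^2$, then at least $yH^{-C}$ primes of norm at most $y$ have a prime element in $J$.
\item There is a probability measure on the prime elements $\varpi\in J$ at primes $\lambda$ with $\log N\lambda\le CH\log H$ with the following property. For every $\fp\notin S_0$ with $N\fp\le e^H$, the probability that $(\nu(\varpi)/\fp)=-1$ is at least $\frac12-H^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cC$ be the quotient of $T_E(\bA_F)$ by $T_E(F)$, by all the $V_\ell$, and by $T_E(F_\ell)$ for the real $\ell\ne v$. In the split case divide also by $\Theta$, and use Dirichlet characters below. The group $\cC$ is compact, and the image of $\Theta$ in it is open. A prime $\mathfrak l$ of $E$ over a split prime $\lambda\notin S_0\cup S_1$ has a class in $\cC$. If this class lies in the image of $J$, there is a prime element at $\lambda$ in $J$.

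Let $\omega$ be the characteristic function of the image of $J$. If $\cC$ is one-dimensional over $\bR$, take instead the tent function of height $1$ on this image. The mean $\bar\omega$ of $\omega$ is at least $H^{-O(1)}$. Up to an error $O(\bar\omega H^{-2})$, the function $\omega$ is a linear combination of characters of analytic conductor $H^{O(1)}$, with coefficients of total size $O(1)$. The group $\cC$ has only finitely many real characters, so their exceptional zeros are harmless. If $C$ is large, \eqref{eq:PNT} gives
\[\sum_{N\mathfrak l\le y}\omega(\mathfrak l)\log N\mathfrak l=\bar\omega y\,(1+O(H^{-2}))\]
in the range of (1). The primes $\mathfrak l$ excluded above contribute $O(\sqrt y)$. This proves (1).

For (2), take $\log y=CH\log H$, and give $\mathfrak l$ the weight $\omega(\mathfrak l)\log N\mathfrak l$. Let $a'$ generate $\fp\cO_{F,S}$, and let $\chi$ be the character of $F(\sqrt{a'})/F$. Hilbert reciprocity gives $\chi(\lambda)=(\nu(\varpi)/\fp)$.

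Apply \eqref{eq:PNT} to $\psi\cdot(\chi\circ\Nm_{E/F})$ for the characters $\psi$ used above. These twists are ramified at $\fp$, so they are nontrivial, and they satisfy $\log q\ll H$. For large $C$ the error terms total $O(\bar\omega yH^{-2})$. An exceptional term occurs only for real $\psi$. Such a $\psi$ is trivial on $\Theta$, so its coefficient in $\omega$ is positive and the exceptional term is negative. Hence the mean of $(\nu(\varpi)/\fp)$ is at most $O(H^{-2})$, which proves (2).
\end{proof}

\subsection{Removing the small primes}

\begin{proposition}\label{prop:remove}
Fix $\xi>0$, let $H$ be large, and let $J$ be a window. Give the primes $\fp\notin S_0$ with $N\fp\le e^H$ weights in $[0,1]$, of total at most $N$, where $N\ge1$. Then there is $M\subset J$ with
\[2^{\#M}\le2N^{1+\xi},\qquad \log N\fn(M)\ll_\xi H(\log H)^2,\]
such that the primes surviving $M$ have total weight less than $1$.
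\end{proposition}
\begin{proof}
We first record a large sieve inequality. Let $\alpha$ range over the elements of $\cO_F$ whose conjugates are all at most $b$ in absolute value, where $b\ge e^{3H}$. Let $\fp$ range over the primes in the statement. For $\fp\ne\fp'$, the product of Legendre symbols $(\alpha/\fp)(\alpha/\fp')$ has mean zero and period at most $e^{2H}$. Its sum is therefore $O(e^{2H}b^{n-1})$. Bounding the row sums of the Gram matrix gives
\begin{equation}\label{eq:sieve}
\sum_\fp\Bigl|\sum_\alpha c_\alpha(\alpha/\fp)\Bigr|^2\ll b^n\sum_\alpha|c_\alpha|^2.
\end{equation}

Let $1\le k\le H$ be an integer, and put $\log y=\max(3nH/k,\,C(\log H)^2)$. By Lemma \ref{lem:equi}(1), there is a set $\Omega\subset J$ of at least $yH^{-C}$ prime elements at distinct primes of norm at most $y$. Represent each $\nu(\varpi)$ by a generator of $\lambda\mathfrak b^2$ whose conjugates are $O(y^{1/n})$. Here $\mathfrak b$ comes from a fixed finite set of integral ideals supported in $S$. A product of $k$ of these numbers determines its factors up to order. So \eqref{eq:sieve} gives
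\[\sum_\fp\Bigl|\sum_{\varpi\in\Omega}(\nu(\varpi)/\fp)\Bigr|^{2k}\le O(y)^k\,k!\,(\#\Omega)^k.\]
Fix a small $\zeta>0$. It follows that the inner sum exceeds $\zeta\,\#\Omega$ for at most $H^{C_1k}$ primes $\fp$, where $C_1\ge1$ is a constant. Every other $\fp$ survives $\{\varpi\}$ for a proportion at most $\frac12+\zeta$ of the $\varpi\in\Omega$.

We now build $M$ one element at a time. Let $N'\ge1$ be the total weight of the current survivors; note that $N'\ll e^H$. We claim that some $\varpi\in J$ reduces it to at most $(\frac12+2\zeta)N'$.

If $\zeta N'\ge H^{C_1}$, take the largest $k$ with $H^{C_1k}\le\zeta N'$, and average over $\Omega$. This gives such a $\varpi$ with
\[\log N\lambda\ll\frac{H\log H}{\log N'}+(\log H)^2.\]
If $\zeta N'<H^{C_1}$, average with the measure of Lemma \ref{lem:equi}(2). This gives such a $\varpi$ with $\log N\lambda\ll H\log H$. In both cases the weight strictly decreases, so $\lambda$ is a new prime by \eqref{eq:nu}.

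We stop when $N'<1$. For small $\zeta$ this gives $2^{\#M}\le2N^{1+\xi}$. The quantity $\log N'$ starts at $O(H)$ and falls by at least a fixed amount at each step. So there are $O(H)$ steps of the first kind, over which $\sum1/\log N'\ll\log H$, and $O(\log H)$ steps of the second kind. Summing $\log N\lambda$ gives the bound for $\fn(M)$.
\end{proof}

\subsection{Many negative symbols}
Outside the split case, choose $s_*\in F_v$ with $H^{-3}\le|s_*|\le H^{-2}$, and let $J_*$ be the window centred at $[s_*]$. In the split case put $J_*=\Theta$.

\begin{proposition}\label{prop:many}
Let $H$ be large and let $M\subset J_*$ have at most $H$ elements. Suppose that $H\le\log Y\le H^2$ and $N\fn(M)\le\sqrt Y$. Then there are at least $YH^{-O(1)}$ ideals $\fn(\Lambda)$ of norm at most $Y$, prime to $\fn(M)$, with $e(\Lambda\cup M)=-1$.
\end{proposition}
\begin{proof}
Write $M=\{\varpi_1,\dots,\varpi_m\}$. Outside the split case we have $\varpi_j=[s_j]$ with $|s_j-s_*|<H^{-7}$. Take $\Lambda=\{\varpi_0\}$, where $\varpi_0=\theta_x\varpi_1\cdots\varpi_m[s_0]$ and $|s_0|<H^{-5}$. By Lemma \ref{lem:formula},
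\[e(\Lambda\cup M)=\prod_{I\subset\{1,\dots,m\}}f\Bigl(\theta_x\Bigl[s_0+2\sum_{j\in I}s_j\Bigr]\Bigr).\]
For nonempty $I$, the sum $\sum_{j\in I}s_j$ is within $H^{-6}$ of $\#I\cdot s_*$. Its absolute value therefore lies between $\frac12H^{-4}$ and $2H^{-1}$. By Lemma \ref{lem:jump}, the corresponding factor is independent of $s_0$, and so $e(\Lambda\cup M)$ is a constant times $\eta(s_0)$. It equals $-1$ for all $\varpi_0$ in some window. Now apply Lemma \ref{lem:equi}(1).

In the split case, $\Theta=\bR_{>0}$. The prime elements are the $\lambda^{\pm1}$ for primes $\lambda$ in certain residue classes, and we may assume $\varpi_j=\lambda_j$. The points $P_{\theta u_0}$ form a geodesic between two cusps, so $f$ changes sign only finitely often, and at least once. Let $\theta_1$ be the last sign change.

Take $\Lambda=\{\lambda,\lambda'\}$ with $\lambda/(\lambda'\lambda_1\cdots\lambda_m)$ in a fixed short interval just below $\theta_1$. All the other arguments in Lemma \ref{lem:formula} exceed $\theta_1$. The number of factors is even, so their product is $-1$. The prime number theorem in progressions gives $\gg Y/(\log Y)^2$ such pairs with $\lambda\lambda'\le Y$.
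\end{proof}

\section{Proof of main theorem}

We may assume $0<\varepsilon<1/4$. Let $c>0$ be small in terms of $\varepsilon$ and the data of \S3. For large $X$, put
\[z=\exp\bigl(c\log_2X/(\log_3X)^2\bigr),\qquad H=\varepsilon^{-1}\log z,\qquad Y=(\log X)^{2-\varepsilon/2}.\]
Then $H\le\log Y\le H^2$. Suppose that alternative (2) of Theorem \ref{thm:main} fails. By \eqref{eq:P},
\begin{equation}\label{eq:few}
\#\{\fp\in\cP:N\fp\le X'\}\ll X'^{\,1/2-\varepsilon}\qquad(z\le X'\le Y^2).
\end{equation}
We prove alternative (1).

\subsection{}
Give each $\fp\in\cP\cup S_1$ with $N\fp\le e^H$ the weight $\min(1,\sqrt{z/N\fp})$, and give the other primes weight $0$. By \eqref{eq:few}, the total weight is $O(z^{1/2-\varepsilon})$. Proposition \ref{prop:remove} with $\xi=\varepsilon/2$ gives $M\subset J_*$ such that
\begin{equation}\label{eq:M}
2^{\#M}\le z^{(1-\varepsilon)/2},\qquad N\fn(M)\le(\log X)^{\varepsilon/4}.
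\end{equation}
The second bound holds for small $c$, because $H(\log H)^2\le c\varepsilon^{-1}\log_2X$.

The survivors of $M$ have total weight less than $1$. In particular no prime of $S_1$ survives, and no prime of $\cP$ of norm at most $z$ survives. Let $\cP'$ be the set of primes of $\cP$ that survive $M$. Using the weights up to $e^H$, and \eqref{eq:few} beyond that point, we get
\begin{equation}\label{eq:tail}
\sum_{\fp\in\cP',\ N\fp\le Y^2}N\fp^{-1/2}\ll z^{-1/2}+e^{-\varepsilon H}\ll z^{-1/2}.
\end{equation}

\subsection{}
By Proposition \ref{prop:many}, there are at least $YH^{-O(1)}$ ideals $\fn(\Lambda)$ of norm at most $Y$ with $e(\Lambda\cup M)=-1$. For each of them, Proposition \ref{prop:reciprocity} gives a prime $\fp\in\cP'$ attached to $\Lambda\cup M$, at which $g(Z_{\Lambda\cup M})$ has odd valuation. We have $N\fn(\Lambda\cup M)\le(\log X)^{2-\varepsilon/4}$. So Lemma \ref{lem:height}, applied with $\varepsilon/32$, shows that $N\fp\le X$.

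\subsection{}
By Proposition \ref{prop:sparse}, \eqref{eq:M} and \eqref{eq:tail}, the number of these ideals whose prime has $N\fp\le Y^2$ is
\[\ll2^{\#M}\,Y\sum_{\fp\in\cP',\ N\fp\le Y^2}N\fp^{-1/2}\ll Yz^{-\varepsilon/2}=Ye^{-\varepsilon^2H/2}.\]
For large $X$ this is less than half of them. By the same proposition, a prime with $N\fp>Y^2$ accounts for $O(2^{\#M})=O(\sqrt z)$ ideals. Hence
\[\#\{\fp\in\cP:N\fp\le X\}\gg YH^{-O(1)}z^{-1/2}=(\log X)^{2-\varepsilon/2-o(1)}.\]
Together with \eqref{eq:P}, this gives $\pi_x(X)\ge(\log X)^{2-\varepsilon}$ and proves Theorem \ref{thm:main}. \qed

\section{Examples}\label{sec:examples}

Let $A$ be an abelian variety over a number field $K'\subset\bC$, with Mumford--Tate group $\mathsf M$. Assume that the connected centre of $\mathsf M$ is $\mathbb G_m$, and that its adjoint Shimura datum is that of $\Sh$. Embed $F$ in $\bC$ by the split real place of $B$, and let $x\in\Sh(\oF)$ be the point defined by $A$.

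\begin{lemma}\label{lem:AV}
We have $K\subset K'F$. On $\Gal(\oF/K'F)$, the adjoint representation of $\rho$ is the action on $\Lie(\mathsf M^{\mathrm{der}})$ inside the endomorphisms of the adelic Tate module of $A$. At a place of good reduction above a prime $v$ where $B$ is split, $A$ is supersingular if and only if $x$ is.
\end{lemma}
\begin{proof}
The Shimura variety of $\mathsf M$ has reflex field $F$, and parametrizes abelian varieties with Hodge tensors and level structure. Let $A$ correspond to $[h,1]$, and let $r$ be its adelic Galois representation. If $\sigma$ fixes $K'F$, then $\sigma[h,1]=[\gamma h\gamma^{-1},\gamma r(\sigma)]$. Here $\gamma$ is an automorphism of $H_1(A(\bC),\bQ)$ carrying the conjugated tensors to the original ones.

Comparing Mumford--Tate groups shows that $\gamma$ normalizes $\mathsf M$. The automorphism it induces on $\mathsf M^{\mathrm{ad}}$ preserves the unique noncompact real factor. It is therefore $F$-linear, and so inner. Passing to the adjoint Shimura variety gives the first two assertions.

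For the last assertion, let $p$ be the residue characteristic, and work over a finite extension of $\breve F_v$. The adjoint $p$-adic representation is a direct sum over the places of $F$ above $p$. By (I1), we may assume that the summands other than the one at $v$ are trivial. The summand at $v$ consists of the trace zero endomorphisms of the rational Tate module of the divisible module of $x$.

If this divisible module is connected, it is isoclinic, and the summand has only slope zero. If not, the homomorphisms from the \'etale part to the connected part form a subrepresentation of nonzero slope. So $x$ is supersingular exactly when the Newton cocharacter of $A$ is central in $\mathsf M$. As the connected centre is $\mathbb G_m$, this means that $A$ is supersingular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Mumford}]
A non-CM fourfold in one of Mumford's families satisfies the assumptions above \cite[\S4]{Mu}. In case (1), the field $K'F$ has a real place because $F$ is totally real, and hence so does $K$. In case (2), a place of $K'F$ above the given prime has completion $F_v$ for some $v\mid p$. The place of $K$ below it is reflecting, by Lemmas \ref{lem:AV} and \ref{lem:level}. So Theorem \ref{thm:main} applies. By Lemma \ref{lem:AV}, all but finitely many of the primes counted by $\pi_x$ lie below primes of good supersingular reduction of $A$. This bounded loss is absorbed by decreasing $\varepsilon$.
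\end{proof}

\begin{example}
The proof used only the assumptions on $\mathsf M$. So Theorem \ref{thm:Mumford} also holds for the non-CM Kuga--Satake varieties attached, as in \cite{C25}, to an arbitrary pair $(F,B)$. It holds as well for non-CM abelian surfaces with quaternionic multiplication of any discriminant.
\end{example}

\end{document}
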